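\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Dense ideals in the Levy collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{Notation}{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\CH}{\mathsf{CH}}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Ult}{Ult}
\newcommand{\Pc}{\mathcal{P}_{\omega_1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
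\newcommand{\X}{\mathbb{X}}
\newcommand{\res}{\mathord{\upharpoonright}}

\begin{document}

\begin{abstract}
We show that (assuming large cardinals) the Levy collapse alone produces dense ideals. Specifically, if $\kappa$ is an inaccessible limit of ${<}\kappa$-supercompact cardinals, then $\Coll(\omega_1,{<}\kappa)$ forces that there is a normal $\omega_1$-dense ideal on $\omega_1$. More generally, for every regular uncountable $\lambda<\kappa$, $\Coll(\lambda,{<}\kappa)$ forces that every stationary subset of $\Pc(\lambda)$ carries a normal fine $\lambda$-dense ideal.

The proof isolates a notion of existential closure for generic ultrapowers. Every well-founded generic ultrapower embeds in an existentially closed one, and chains of existentially closed ultrapowers have well-founded limits. The supply of such ultrapowers comes from Poveda's recent analysis of the stationary tower at a supercompact cardinal.
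\end{abstract}

\maketitle

The only prerequisites for this paper are forcing and the basic theory of the countable stationary tower, for which we refer to \cite{Larson}. We begin with the results.

\begin{Notation}
\emph{}
\begin{itemize}
\item $\Pc(A)$ is the set of countable subsets of $A$.
\item A proper ideal $I$ on $\Pc(\lambda)$ is \emph{fine} if it contains $\{x:\alpha\notin x\}$ for all $\alpha<\lambda$. It is \emph{normal} if it is closed under diagonal unions of length $\lambda$. Normal fine ideals are countably complete.
\item $I$ is \emph{$\lambda$-dense} if its quotient algebra has a dense subset of size at most $\lambda$.
\item $\Coll(\lambda,{<}\gamma)$ is the set of partial functions $p$ on $\gamma\times\lambda$ of size less than $\lambda$ with $p(\alpha,i)<\alpha$, ordered by reverse inclusion.
\end{itemize}
\end{Notation}

\begin{Theorem}\label{main}
Let $\kappa$ be an inaccessible limit of ${<}\kappa$-supercompact cardinals, let $\lambda<\kappa$ be regular and uncountable, and let $H$ be $V$-generic for $\Coll(\lambda,{<}\kappa)$.

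Then in $V[H]$ every stationary $S\subseteq\Pc(\lambda)$ belongs to the dual filter of a normal fine $\lambda$-dense ideal on $\Pc(\lambda)$.

In particular, $\Coll(\omega_1,{<}\kappa)$ forces that there is a normal $\omega_1$-dense ideal on $\omega_1$.
\end{Theorem}

Foreman, Magidor and Shelah \cite{FMS} proved that the Levy collapse of a supercompact cardinal to $\omega_2$ adds an $\omega_2$-saturated ideal on $\omega_1$. Woodin reduced the hypothesis to a Woodin cardinal (see \cite[Chapter 2]{Woodin}). This leaves the problem of whether, for a large enough cardinal, the ideal can be $\omega_1$-dense. To our knowledge it was not even known whether large cardinals imply that \emph{some} countably closed forcing adds an $\omega_1$-dense ideal. Theorem \ref{main} settles both questions.

The earlier constructions of dense ideals that we know of are of three kinds.
\begin{itemize}
\item Some turn a large cardinal into the critical point of the ideal. This is how Woodin obtained an $\omega_1$-dense ideal from an almost huge cardinal (see \cite{Foreman}), and how Eskew \cite{Eskew} obtained $\lambda$-dense ideals on $\Pc(\lambda)$. In both models the ground model's $\omega_1$ is countable.
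\item Some force over models of determinacy, as in \cite{Woodin} and in the recent work of Mohammadpour and Sargsyan \cite{MS}. These give far better bounds on consistency strength than our hypothesis does.
\item Shelah \cite{Shelah} and Lietz \cite{Lietz} obtain dense ideals on $\omega_1$ while preserving $\omega_1$, by iterations which destroy stationary sets along the way. Lietz makes the nonstationary ideal itself $\omega_1$-dense, from the same hypothesis as ours. His forcing adds reals.
\end{itemize}
The forcing of Theorem \ref{main} is ${<}\lambda$-directed closed, so it leaves $H_\lambda$ untouched and preserves many strong principles. For example:

\begin{Corollary}\label{cor}
Let $\kappa$ be as in Theorem \ref{main}.
\begin{enumerate}[(1)]
\item $\Coll(\omega_1,{<}\kappa)$ forces that there is a uniform ultrafilter $D$ on $\omega_1$ with $|\omega^{\omega_1}/D|=\aleph_1$.
\item If $\MM^{++}$ holds, then $\Coll(\omega_2,{<}\kappa)$ forces that $\MM^{++}$ holds and that $\Pc(\omega_2)$ carries a normal fine $\omega_2$-dense ideal.
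\end{enumerate}
\end{Corollary}

The method also applies to the collapse of $\kappa$ to $\omega_1$.

\begin{Theorem}\label{levy}
Let $\kappa$ be as in Theorem \ref{main} and let $G$ be $V$-generic for $\Coll(\omega,{<}\kappa)$. In $V[G]$ there is an elementary $j:V\to N$ such that $j(\omega_1^V)=\kappa$ and $N$ is transitive and closed under countable sequences.
\end{Theorem}

Ketchersid, Larson and Zapletal \cite{KLZ} obtained a countably closed generic embedding with critical point $\omega_1^V$ in a homogeneous forcing extension, from a weaker hypothesis. The point of Theorem \ref{levy} is that the Levy collapse suffices.

Our strategy resembles that of Viale \cite{Viale}, who treats generic absoluteness as a form of existential closure. He singles out the existentially closed structures among the generically iterable ones, shows that there are enough of them, and iterates them for $\omega_1$ steps. We work with generic ultrapowers of $V_\kappa$. An ultrapower counts as existentially closed if every witness which can be added by forcing over the ambient model can already be added by forcing over the ultrapower. The new point is Theorem \ref{chain}: this property alone makes direct limits well-founded. An iteration through existentially closed ultrapowers therefore never breaks down, whatever choices are made along the way.

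The existence of such ultrapowers rests on a discovery of Poveda \cite{Poveda}. He showed that an extension by the stationary tower at a supercompact cardinal looks locally like a forcing extension of the generic ultrapower. Lemma \ref{tower} is the form of this result that we need. It uses his poset of elementary submodels, and we give a direct proof.

There are two sections.
\begin{itemize}
\item Section \ref{sec:ec} develops the theory of existentially closed ultrapowers. It makes no mention of ideals.
\item Section \ref{sec:dense} applies it to prove Theorems \ref{main} and \ref{levy} and Corollary \ref{cor}.
\end{itemize}

\section{Existential closure versus well-foundedness for generic ultrapowers}\label{sec:ec}

\subsection{Generic embeddings}

\begin{notation}
In this section $M$ is a transitive set model of $\ZFC$ all of whose elements are countable in the ambient universe. A \emph{generic extension} of $M$ is an extension by a poset belonging to $M$. By the assumption on $M$, generic filters over $M$ and over its generic extensions exist. We write $M_\xi$ for $V_\xi^M$.
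\end{notation}

We use freely the intermediate model theorem \cite[Chapter 15]{Jech}. If $z\in M[G]$ is a subset of an element of $M$, then $M[z]$ is a generic extension of $M$, and $M[G]$ is a generic extension of $M[z]$.

\begin{definition}
An elementary $j:M\to N$ with $N$ transitive is a \emph{generic embedding} if for some limit ordinal $\xi\in M$:
\begin{itemize}
\item $N=\{j(f)(a): f\in M \text{ is a function on } M_\xi,\ a\in j(M_\xi)\}$;
\item $j\res M_{\xi+1}$ belongs to a generic extension of $M$.
\end{itemize}
We call $\xi$ a \emph{bound} and $j\res M_{\xi+1}$ a \emph{code} for $j$.
\end{definition}

Thus $N$ is the extender ultrapower of $M$ by the code. If the code is in $M[G]$, then $N$ and $j$ are classes of $M[G]$, uniformly definable from the code and a predicate for $M$. So $N$ has the same ordinals as $M$, and every larger limit ordinal of $M$ is also a bound. Being the code of a generic embedding is a first order property\footnote{A cofinal $\Sigma_1$-elementary embedding of a model of $\ZFC$ is fully elementary.} in $(M[G],\in,M)$.

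\begin{definition}
A generic embedding $j:M\to N$ is \emph{existentially closed}, or \emph{ec}, if the following holds. Whenever $M[G]$ is a generic extension containing a code for $j$, and $z\in M[G]$ is a set of ordinals, $N[z]$ is a generic extension of $N$.
\end{definition}

Recall that the countable tower $\Q_{<\delta}$ consists of the sets $a\in V_\delta$ which are stationary in $\Pc(\bigcup a)$. It is ordered by $b\leq a$ if $\bigcup a\subseteq\bigcup b$ and $Y\cap\bigcup a\in a$ for all $Y\in b$. We need the following theorem of Woodin \cite[Section 2.7]{Larson}.

\begin{fact}\label{woodin}
Let $\delta$ be Woodin in $M$, and let $g$ be $M$-generic for $\Q_{<\delta}^M$. Then the generic ultrapower $j_g:M\to N_g$ is well-founded, and:
\begin{itemize}
\item $j_g(\omega_1^M)=\delta$;
\item for all $s\in M$ with $|s|^M<\delta$, $j_g[s]$ belongs to $N_g$ and is countable there;
\item for $a\in\Q_{<\delta}^M$, $a\in g$ if and only if $j_g[\bigcup a]\in j_g(a)$;
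\item every element of $N_g$ is $j_g(F)(j_g[M_\xi])$ for some $\xi<\delta$ and $F\in M$.
\end{itemize}
\end{fact}

In particular $j_g$ is a generic embedding with bound $\delta$. Recall also that supercompact cardinals are Woodin.

\subsection{Ultrapowers by the tower at a supercompact cardinal are ec}

\begin{lemma}\label{tower}
Let $\delta$ be supercompact in $M$, and let $g$ be $M$-generic for $\Q_{<\delta}^M$. Then $j_g$ is ec.
\end{lemma}

\begin{proof}
Write $j:M\to N$ for $j_g$. Fix $\theta>\delta$ of cofinality $\omega$ in $M$, and make the following definitions in $M$.
\begin{itemize}
\item $\X$ is the set of countable $X\prec M_\theta$. We let $Y\leq X$ if $X\subseteq Y$ and $Y\cap M_\xi=X\cap M_\xi$ for all $\xi\in X\cap\delta$.
\item $\mathcal S$ is the set of $s\prec M_\theta$ such that $|s|<\delta$ and $s\cap M_\delta$ is transitive.
\end{itemize}
Since $\delta$ is inaccessible in $M$, $\mathcal S$ is directed under inclusion and has union $M_\theta$. If $s\in\mathcal S$, then $j[s]\in j(\X)$, and $M_\xi\subseteq s$ for all $\xi\in s\cap\delta$. Hence $j[s']\leq j[s]$ whenever $s\subseteq s'$ are in $\mathcal S$. It follows that
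\[
K_\theta=\{X\in j(\X): j[s]\leq X\text{ for some }s\in\mathcal S\}
\]
is a filter on $j(\X)$. It belongs to $M[g]$, and its union is $j[M_\theta]$.

\begin{claim}
$K_\theta$ is $N$-generic for $j(\X)$.
\end{claim}

\begin{proof}
Every dense open subset of $j(\X)$ in $N$ has the form $j(F)(j[M_\xi])$, where $\xi<\delta$ and all values of $F$ are dense open in $\X$. Fix such $F$ and $\xi$, and fix $a\in\Q_{<\delta}^M$. It suffices to find $b\leq a$ and $s\in\mathcal S$ such that $b$ forces $j[s]\in j(F)(j[M_\xi])$. Increasing $\xi$, and lifting $a$ and $F$, we may assume that $\bigcup a=M_\xi$.

Work in $M$, and let
\[
T=\{Y\in\X: Y\cap M_\xi\in a\text{ and }Y\in F(Y\cap M_\xi)\}.
\]
We check that $T$ is stationary in $\Pc(M_\theta)$. Let $f:M_\theta^{<\omega}\to M_\theta$, and let $\langle\theta_n:n<\omega\rangle$ be cofinal in $\theta$. Each $f_n=f\cap(M_{\theta_n}^{<\omega}\times M_{\theta_n})$ is an element of $M_\theta$. As $a$ is stationary, there is $X\in\X$ which contains $\xi$ and all the $f_n$, and has $X\cap M_\xi\in a$. Choose $Y\leq X$ in the dense set $F(X\cap M_\xi)$. Then $Y\cap M_\xi=X\cap M_\xi$, so $Y\in T$. Moreover $Y$ is closed under $f=\bigcup_nf_n$, because $Y\prec M_\theta$ contains each $f_n$.

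Let $i$ be an embedding witnessing that $\delta$ is $|M_\theta|$-supercompact. Then $\xi\in i[M_\theta]\in i(\mathcal S)$. The set $i(T)$ includes $\{i[Y]:Y\in T\}$, which is stationary in $\Pc(i[M_\theta])$. By elementarity there is $s\in\mathcal S$ such that $\xi\in s$ and $T\cap\Pc(s)$ is stationary in $\Pc(s)$.

Let $\pi$ be the transitive collapse of $s$. It is the identity on $M_\xi\subseteq s$. Therefore
\[
b=\{\pi[Y]:Y\in T\cap\Pc(s)\}
\]
is a condition of $\Q_{<\delta}$ below $a$. It forces that $j[s]\in j(T)$. Since $j[s]\cap j(M_\xi)=j[M_\xi]$, it forces that $j[s]\in j(F)(j[M_\xi])$.
\end{proof}

The model $N[K_\theta]\subseteq M[g]$ contains $j[M_\theta]$. Taking the transitive collapse, we see that it contains $M_\theta$ and $j\res M_\theta$, and therefore $g$.

Now let $M[G]$ contain a code for $j$, and let $z\in M[G]$ be a set of ordinals. Then $g\in M[G]$, so $M[G]=M[g][h]$ for some $h$ generic over $M[g]$. For large enough $\theta$, the poset for $h$ and a name for $z$ belong to $N[K_\theta]$. The filter $h$ is generic over $N[K_\theta]$, and $z\in N[K_\theta][h]$. Hence $N[z]$ is a generic extension of $N$.
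\end{proof}

\subsection{Density of the ec embeddings}

The next lemma shows that every generic embedding is a factor of a tower embedding. Its proof pulls a countable object back along a generic embedding by absoluteness. This device is familiar from the certificates of Asper\'o and Schindler \cite{AS}, and we borrow their term.

\begin{lemma}\label{factor}
Let $j:M\to N$ be a generic embedding with a code in $M[G]$, and let $x\in M[G]$ be a subset of $N$. For every sufficiently large Woodin cardinal $\delta$ of $M$ there are an $M$-generic $g\subseteq\Q_{<\delta}^M$ and an elementary $k:N\to N_g$ such that:
\begin{itemize}
\item $k\circ j=j_g$;
\item $k[x]$ belongs to $N_g$ and is countable there.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a bound $\xi$ for $j$ with $x\subseteq j(M_\xi)$. Let $R$ be the poset for $G$, and fix names for $j\res M_{\xi+1}$ and $x$. Restricting $R$ below a condition in $G$, we may assume that for \emph{every} $M$-generic $G'\subseteq R$ these names give a generic embedding $j^{G'}:M\to N^{G'}$ with bound $\xi$, and a set $x^{G'}\subseteq j^{G'}(M_\xi)$.

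In $M$ fix the following objects.
\begin{itemize}
\item The set $\mathcal D$ of dense subsets of $R$.
\item A set $\mathcal N$ of names such that $j^{G'}(M_\xi)=\{\tau^{G'}:\tau\in\mathcal N\}$ for all generic $G'$.
\item The set $E$ of triples $(p,\vec\tau,B)$ such that, for some $n$, $\vec\tau\in\mathcal N^n$, $B\subseteq M_\xi^n$, and $p$ forces $\vec\tau\in j^{\dot G}(\check B)$.
\item An ordinal $\theta$ such that $M_\theta$ contains $R$, $\mathcal D$, $\mathcal N$, $E$, $M_{\xi+1}$ and the two names.
\end{itemize}
For $r\in R$, an \emph{$r$-certificate} is a triple $(X,\Gamma,\ell)$ such that:
\begin{enumerate}[(a)]
\item $X$ is a countable subset of $M_\theta$;
\item $\Gamma\subseteq R\cap X$ is downward directed, contains $r$, and meets every $D\in\mathcal D\cap X$;
\item $\ell:\mathcal N\cap X\to M_\xi$;
\item if $p\in\Gamma$, $\vec\tau\in(\mathcal N\cap X)^{<\omega}$, $B\in X$ and $(p,\vec\tau,B)\in E$, then $\ell(\vec\tau)\in B$.
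\end{enumerate}
Here $\ell$ acts on tuples coordinatewise. In $M$, let $S_r$ be the set of first components of $r$-certificates.

\begin{claim}
In $M$, $S_r$ is stationary in $\Pc(M_\theta)$ for all $r\in R$.
\end{claim}

\begin{proof}
Let $f:M_\theta^{<\omega}\to M_\theta$ be in $M$. An $r$-certificate with $X$ closed under $f$ can be enumerated in $\omega$ steps. Each requirement on it either forbids a finite configuration, or asks for a witness attached to a finite configuration. Fix a bookkeeping which assigns to each request a step at which it must be met. The finite attempts then form a tree $T\in M$, defined in an absolute way from $M_\theta,M_\xi,R,r,\mathcal D,\mathcal N,E,f$. This tree has an infinite branch if and only if there is such a certificate.

Let $G'\ni r$ be $M$-generic, and put $j'=j^{G'}$. Consider the triple
\[
\bigl(j'[M_\theta],\ j'[G'],\ j'(\tau)\mapsto\tau^{G'}\bigr).
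\]
In the ambient universe it is a certificate relative to the $j'$-images of the parameters, and its first component is closed under $j'(f)$. For clause (d), note that if $p\in G'$ and $(p,\vec\tau,B)\in E$, then $\vec\tau^{\,G'}\in j'(B)$.

Hence $j'(T)$ has an infinite branch. Since $N^{G'}$ is a transitive model of $\ZFC$, it contains such a branch. By elementarity $T$ has an infinite branch in $M$.
\end{proof}

Let $\delta>\theta$ be Woodin in $M$. Say that $(g,k)$ \emph{completes} a generic filter $G'\subseteq R$ if it satisfies the conclusion of the lemma for $j^{G'}$ and $x^{G'}$. Such a $k$ is determined by the set $k\res j^{G'}(M_\xi)$.

\begin{claim}
For all $r\in R$ there is an $M$-generic $G'\ni r$ which is completed in a generic extension of $M[G']$.
\end{claim}

\begin{proof}
Let $g\subseteq\Q_{<\delta}^M$ be $M$-generic with $S_r\in g$. Then $j_g[M_\theta]\in j_g(S_r)$, so $N_g$ contains a certificate $(j_g[M_\theta],\Gamma,\ell)$ relative to the $j_g$-images of the parameters. By (b), the upward closure $G'$ of $j_g^{-1}[\Gamma]$ is an $M$-generic filter containing $r$. Put $j'=j^{G'}$. For $\vec\tau\in\mathcal N^n$ and $B\subseteq M_\xi^n$ in $M$, clause (d) applied to $B$ and to its complement gives
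\begin{equation}\label{los}
\vec\tau^{\,G'}\in j'(B)\iff \ell(j_g(\vec\tau))\in j_g(B).
\end{equation}
Define
\[
k\bigl(j'(f)(\tau^{G'})\bigr)=j_g(f)\bigl(\ell(j_g(\tau))\bigr).
\]
Apply \eqref{los} to the sets $B=\{\vec u: M\models\varphi(f_1(u_1),\dots,f_n(u_n))\}$. This shows that $k:N^{G'}\to N_g$ is well defined and elementary. Constant functions show that $k\circ j'=j_g$, and the identity function shows that $k(\tau^{G'})=\ell(j_g(\tau))$.

The model $N_g$ contains $\Gamma$, $\ell$, $M_\theta$ and $j_g\res M_\theta$, and $M_\theta$ is countable there. So it contains $G'$, $x^{G'}$ and $k\res j'(M_\xi)$. Therefore $k[x^{G'}]$ belongs to $N_g$ and is countable there. Finally, $M[g]$ is a generic extension of $M[G']$.
\end{proof}

By the claim, densely many conditions of $R$ force that $\dot G$ is completed in some further generic extension. Hence $G$ is completed.
\end{proof}

\subsection{Chains of ec embeddings}

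\begin{definition}
A \emph{chain over $M$} is a sequence $\langle k_n:N_n\to N_{n+1}\mid n<\omega\rangle$ of elementary embeddings with $N_0=M$ such that:
\begin{itemize}
\item the compositions $j_n:M\to N_n$ are generic embeddings with a common bound $\xi$;
\item the \emph{code} $c=\langle k_n\res j_n(M_{\xi+1}):n<\omega\rangle$ belongs to a generic extension of $M$.
\end{itemize}
\end{definition}

The code $c$ yields codes for all the $j_n$, and $k_n(j_n(f)(a))=j_{n+1}(f)(k_n(a))$. So the chain and its direct limit are uniformly definable from $c$ and $M$. If the direct limit is well-founded, we identify it with its transitive collapse. The limit map is then a generic embedding with bound $\xi$.

\begin{theorem}\label{chain}
Let $\langle k_n:n<\omega\rangle$ be a chain over $M$ such that $j_n$ is ec for all $n>0$. Then its direct limit is well-founded.
\end{theorem}

The proof is the classical least counterexample argument for iterated ultrapowers, which Woodin adapted to generic iterations \cite[Chapter 3]{Woodin}. There each embedding is an ultrapower by a measure or ideal of the current model. Here the $k_n$ are arbitrary, and existential closure lets $N_n$ see the rest of the chain.

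\begin{proof}
Call a chain with code $c$ \emph{good} if there is a set of ordinals $z$ such that $c\in L[z]$ and $N_n[z]$ is a generic extension of $N_n$ for every $n\geq 0$. Here $L[z]$ is constructed up to the height of $M$. The given chain is good, as witnessed by any set of ordinals which codes $c$ in a generic extension of $M$. We show that all good chains have well-founded limits.

Call an ordinal $\beta$ \emph{bad} if some generic extension contains a good chain over the ground model, together with a witness $z$, such that the direct limit is ill-founded below the image of $\beta$. By the definability of forcing, this is a first order property of $\beta$ in the ground model.

Suppose that some good chain over $M$ has an ill-founded limit. The images of the ordinals of $M$ are cofinal in the ordinals of the limit, so $M$ has a bad ordinal. Let $\beta$ be the least one. Fix a chain $\langle k_n:N_n\to N_{n+1}\mid n<\omega\rangle$, with bound $\xi$, and a set $z$ which witness that $\beta$ is bad. There are $n$ and $\beta'<j_n(\beta)$ such that the limit is ill-founded below the image of $\beta'\in N_n$.

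Now $N_n[z]$ is a generic extension of $N_n$ which contains the code of the chain. Hence $\langle k_m:n\leq m<\omega\rangle$ is a chain over $N_n$ in $N_n[z]$, with bound $j_n(\xi)$. For $m\geq n$, $N_m$ is a class of $N_n[z]$, so $N_m[z]\subseteq N_n[z]$. Thus $N_n[z]$ sees that $N_m[z]$ is a generic extension of $N_m$, and $z$ witnesses there that the tail is good.

The tail has the same direct limit as the whole chain. The ordinals of this limit below the image of $\beta'$ form a linear order which has a copy in $N_n[z]$, and its ill-foundedness is absolute. Therefore $\beta'$ is bad in $N_n$. But by elementarity the least bad ordinal of $N_n$ is $j_n(\beta)>\beta'$, a contradiction.
\end{proof}

\section{Generic ultrapowers versus dense ideals for the Levy collapse}\label{sec:dense}

We first describe the plan. After forcing with $\Coll(\lambda,{<}\kappa)$, the further collapse $\Coll(\omega,\lambda)$ turns $\kappa$ into $\omega_1$. In that model we iterate $V_\kappa$ for $\omega_1$ steps through ec embeddings. Along the way we build master conditions for longer and longer pieces of the Levy generic. The outcome is a normal ultrafilter for the Levy extension. Since a poset of size $\lambda$ adds this ultrafilter, the ideal it induces is $\lambda$-dense.

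This last step, and the piecewise construction of master conditions, go back to the almost huge constructions of Magidor and Woodin (see \cite{Foreman,Eskew}). There the embedding is given in the ground model. Here it is built together with the master conditions.

\begin{notation}
Let $\kappa$ and $\lambda$ be as in Theorem \ref{main}. Put $\C_\gamma=\Coll(\lambda,{<}\gamma)$ for $\gamma\leq\kappa$, and $Z=\Pc(\lambda)^V$. As $\C_\kappa$ is countably closed, it does not change $\Pc(\lambda)$.
\end{notation}

\begin{theorem}\label{key}
Let $S\subseteq Z$ be stationary in $V$, and let $H\times h$ be $V$-generic for $\C_\kappa\times\Coll(\omega,\lambda)$. In $V[H][h]$ there is an ultrafilter $U$ on $\mathcal P(Z)^{V[H]}$ such that:
\begin{enumerate}[(1)]
\item $S\in U$;
\item $\{x\in Z:\alpha\in x\}\in U$ for all $\alpha<\lambda$;
\item if $f:Z\to\lambda$ is in $V[H]$ and $\{x:f(x)\in x\}\in U$, then $f$ is constant on a set in $U$.
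\end{enumerate}
\end{theorem}

\subsection{Proofs of Thm.~\ref{main} and Cor.~\ref{cor}}

We derive these from Theorem \ref{key}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $S\in V[H]$ be stationary. By the $\kappa$-chain condition, $S\in V[H\cap\C_\gamma]$ for some $\gamma<\kappa$, and $S$ is stationary there. That model satisfies the hypothesis on $\kappa$ by the Levy--Solovay theorem, and $V[H]$ is an extension of it by $\Coll(\lambda,{<}\kappa)$. So we may assume that $S\in V$.

Work in $V[H]$. Let $\dot U$ be a $\Coll(\omega,\lambda)$-name for an ultrafilter as in Theorem \ref{key}. For $p\in\Coll(\omega,\lambda)$ let
\[
I_p=\{X\subseteq Z: p\Vdash X\notin\dot U\},
\]
and let $I=I_\emptyset$. By (2) and (3), each $I_p$ is a proper normal fine ideal, and $I\subseteq I_p$. By (1), $S$ is in the dual filter of $I$.

Every $X\notin I$ is forced into $\dot U$ by some condition. If $X\cap Y\in I$, no condition forces both $X$ and $Y$ into $\dot U$. Hence antichains of $\mathcal P(Z)/I$ have size at most $\lambda$.

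Fix $p$. Let $\mathcal A$ be maximal among the antichains modulo $I$ contained in $I_p\setminus I$, and let $Y_p$ be a diagonal union of $\mathcal A$. Then $Y_p\in I_p$ by normality, and $A\setminus Y_p\in I$ for all $A\in\mathcal A$ by fineness. By the maximality of $\mathcal A$, it follows that $Y\setminus Y_p\in I$ for all $Y\in I_p$.

Let $X_p=Z\setminus Y_p$, which is not in $I$. Given $X\notin I$, choose $p$ forcing $X\in\dot U$. Then $Z\setminus X\in I_p$, so $X_p\setminus X\in I$. Thus the sets $X_p$ are dense in $\mathcal P(Z)/I$, and there are at most $\lambda$ of them.

For the last assertion of the theorem take $\lambda=\omega_1$ and $S=\omega_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Laver \cite{Laver} showed that $\diamondsuit$ and a normal $\omega_1$-dense ideal on $\omega_1$ yield an ultrafilter as in (1), and $\Coll(\omega_1,{<}\kappa)$ forces $\diamondsuit$. For (2), $\MM^{++}$ is preserved by ${<}\omega_2$-directed closed forcing. This is due to Larson for $\MM$; see \cite[Theorem 4.7]{Cox} for $\MM^{++}$.
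\end{proof}

\subsection{Proof of Thm.~\ref{key}}

We work in $V[H][h]$, where $\kappa=\omega_1$, and apply Section \ref{sec:ec} to $M=V_\kappa^V$. This is a model of $\ZFC$ with unboundedly many supercompact cardinals, and all its elements are countable. The $\kappa$-chain condition gives:
\begin{equation}\label{small}
\text{every hereditarily countable set lies in $M[H\cap\C_\gamma][h]$ for some $\gamma<\kappa$.}
\end{equation}
So any countably many hereditarily countable sets lie in one generic extension of $M$.

In $V$ fix an increasing sequence $\langle\mathcal F_\gamma:\gamma<\kappa\rangle$ of elements of $M$. Here $\mathcal F_\gamma$ is a set of $\C_\gamma$-names for functions from $Z$ to $\lambda$, and every such function in the extension by $\C_\gamma$ has a name in $\mathcal F_\gamma$. Then every $f:Z\to\lambda$ in $V[H]$ has a name in some $\mathcal F_\gamma$.

\subsubsection{The iteration}

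By recursion on $\gamma<\kappa$ we choose:
\begin{itemize}
\item a supercompact cardinal $\delta_\gamma$ of $M$ above $\gamma$, $\lambda$ and $|\mathcal F_\gamma|^M$;
\item an $M$-generic $g_\gamma\subseteq\Q_{<\delta_\gamma}^M$, with ultrapower $j_\gamma:M\to N_\gamma$;
\item commuting elementary maps $k_{\beta\gamma}:N_\beta\to N_\gamma$ for $\beta<\gamma$, with $k_{\beta\gamma}\circ j_\beta=j_\gamma$;
\item a condition $q_\gamma\in j_\gamma(\C_\gamma)$.
\end{itemize}
Put $\sigma_\gamma=j_\gamma[\lambda]\in j_\gamma(Z)$. Since $\sigma_\beta$ is countable in $N_\beta$, we have $k_{\beta\gamma}(\sigma_\beta)=k_{\beta\gamma}[\sigma_\beta]=\sigma_\gamma$. We require that $S\in g_0$ and that:
\begin{enumerate}[(i)]
\item $k_{\beta\gamma}(q_\beta)\subseteq q_\gamma$ for all $\beta<\gamma$;
\item $j_\gamma(p)\subseteq q_\gamma$ for all $p\in H\cap\C_\gamma$;
\item for all $\dot f\in\mathcal F_\gamma$, $q_\gamma$ decides in $N_\gamma$ the value of $j_\gamma(\dot f)(\sigma_\gamma)$.
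\end{enumerate}

At stage $0$ take any suitable $\delta_0$, any generic $g_0$ containing $S$, and $q_0=\emptyset$.

Let $\gamma>0$. Let $N^*$ be the direct limit of the earlier stages, with maps $k_\beta^*:N_\beta\to N^*$ and $j^*:M\to N^*$.

\begin{claim}\label{limit}
$N^*$ is well-founded, and $j^*$ is a generic embedding.
\end{claim}

\begin{proof}
If $\gamma=\beta+1$, then $j^*=j_\beta$. Otherwise choose an increasing sequence $\langle\gamma_n:n<\omega\rangle$ cofinal in $\gamma$. The embeddings $j_{\gamma_n}$ have the common bound $\sup_n\delta_{\gamma_n}<\kappa$. By \eqref{small},
\[
M\to N_{\gamma_0}\to N_{\gamma_1}\to\cdots
\]
is a chain over $M$. Each $j_{\gamma_n}$ is ec by Lemma \ref{tower}. Now apply Theorem \ref{chain}.
\end{proof}

Consider the following subset of $j^*(\C_\gamma)$:
\[
x=\{k^*_\beta(q_\beta):\beta<\gamma\}\cup\{j^*(p):p\in H\cap\C_\gamma\}.
\]
Its elements are pairwise compatible functions. Indeed, the first set is a chain by (i), and the second is directed. Moreover $k_\beta^*(q_\beta)$ has domain contained in $j^*(\beta\times\lambda)$, and by (ii) it extends
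\[
j^*\bigl(p\res(\beta\times\lambda)\bigr)=j^*(p)\res j^*(\beta\times\lambda)
\]
for every $p\in H$. So it is compatible with $j^*(p)$.

By \eqref{small}, $x$ and a code for $j^*$ lie in one generic extension of $M$. Apply Lemma \ref{factor} with a large enough supercompact $\delta_\gamma$. We get $g_\gamma$ and an elementary $k:N^*\to N_\gamma$ such that $k\circ j^*=j_\gamma$ and $k[x]$ is a countable set of $N_\gamma$. Let $k_{\beta\gamma}=k\circ k_\beta^*$.

In $N_\gamma$, $k[x]$ is a countable set of pairwise compatible conditions of $j_\gamma(\C_\gamma)$. Hence $q=\bigcup k[x]$ is a condition, and it satisfies (i) and (ii). Also in $N_\gamma$, the set $j_\gamma[\mathcal F_\gamma]$ is countable and $j_\gamma(\C_\gamma)$ is countably closed. So $q$ has an extension $q_\gamma$ which satisfies (iii). This completes the recursion.

\subsubsection{The ultrafilter}

For $\dot f\in\mathcal F_\gamma$ let $v_\gamma(\dot f)$ be the value decided in (iii). By (i) and elementarity,
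\[
v_\gamma(\dot f)=k_{\beta\gamma}(v_\beta(\dot f))\qquad\text{for }\beta<\gamma\text{ and }\dot f\in\mathcal F_\beta.
\]
In particular, for $\alpha<\lambda$, the truth of $v_\gamma(\dot f)=j_\gamma(\alpha)$ does not depend on $\gamma$, as long as $\dot f\in\mathcal F_\gamma$.

\begin{claim}\label{transfer}
Let $B\subseteq Z\times\lambda^n$ be in $V$, and let $\dot f_1,\dots,\dot f_n\in\bigcup_{\gamma<\kappa}\mathcal F_\gamma$. Suppose that $(x,\dot f_1^H(x),\dots,\dot f_n^H(x))\in B$ for all $x\in Z$. Then for all large enough $\gamma<\kappa$,
\[
(\sigma_\gamma,v_\gamma(\dot f_1),\dots,v_\gamma(\dot f_n))\in j_\gamma(B).
\]
\end{claim}

\begin{proof}
Some $p\in H$ forces the hypothesis. Let $\gamma$ be such that $p\in\C_\gamma$ and all the $\dot f_i$ are in $\mathcal F_\gamma$. Then $p$ forces the hypothesis in $\C_\gamma$. So in $N_\gamma$ the condition $j_\gamma(p)$ forces the corresponding statement for all elements of $j_\gamma(Z)$, and in particular for $\sigma_\gamma$. By (ii), so does $q_\gamma$.
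\end{proof}

By the claim, two names for the same function $f\in V[H]$ have the same value $v_\gamma$ for all large $\gamma$. We may therefore write $v_\gamma(f)$ when $\gamma$ is large. Let $\chi_X$ be the characteristic function of $X$, and put
\[
U=\{X\in\mathcal P(Z)^{V[H]}: v_\gamma(\chi_X)=1\text{ for all large }\gamma\}.
\]
Apply Claim \ref{transfer} to the relations $\chi_X(x)\in\{0,1\}$, $\chi_{Z\setminus X}(x)=1-\chi_X(x)$ and $\chi_{X\cap Y}(x)=\chi_X(x)\chi_Y(x)$. This shows that $U$ is an ultrafilter.

For $X\in V$ the claim shows that $X\in U$ if and only if $\sigma_\gamma\in j_\gamma(X)$ for large $\gamma$. This holds if and only if $\sigma_0\in j_0(X)$. Items (1) and (2) follow.

For (3), suppose that $X=\{x:f(x)\in x\}\in U$. Apply the claim to the relation ``if $\chi_X(x)=1$ then $f(x)\in x$''. We get $v_\gamma(f)\in\sigma_\gamma=j_\gamma[\lambda]$ for large $\gamma$. So there is $\alpha<\lambda$ with $v_\gamma(f)=j_\gamma(\alpha)$ for all large $\gamma$. Let $Y=\{x:f(x)=\alpha\}$. The claim, applied to ``if $f(x)=\alpha$ then $\chi_Y(x)=1$'', gives $Y\in U$. This proves Theorem \ref{key}.\qed

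\subsection{Proof of Thm.~\ref{levy}}

Work in $V[G]$, with $M=V_\kappa^V$. Again $\kappa=\omega_1$, and every hereditarily countable set lies in a generic extension of $M$. Build $g_\gamma$, $j_\gamma$ and $k_{\beta\gamma}$ as above, with $\delta_\gamma>\gamma$ and without the conditions $q_\gamma$. Claim \ref{limit} holds with the same proof, and we are free to choose the set $x$ to which Lemma \ref{factor} is applied at each stage.

Since $\CH$ holds, there are $\kappa$ pairs $(\beta,y)$ with $y$ a countable subset of $N_\beta$. By bookkeeping we arrange that each such pair is treated at some stage $\gamma>\beta$, by taking $x=k_\beta^*[y]$. Then $k_{\beta\gamma}[y]$ is a countable set of $N_\gamma$.

Each $g_\gamma$ is $V$-generic, so $j_\gamma$ extends to the well-founded ultrapower $j_\gamma:V\to\Ult(V,g_\gamma)$. The maps $k_{\beta\gamma}$ extend to these ultrapowers by
\[
j_\beta(f)(a)\mapsto j_\gamma(f)(k_{\beta\gamma}(a)),
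\]
where $f\in V$ is a function on $M_{\delta_\beta}$ and $a\in j_\beta(M_{\delta_\beta})$. The extended maps are elementary by \L o\'s's theorem.

Let $j:V\to N$ be the direct limit, with maps $k_\beta$ from stage $\beta$. Any countably many elements of $N$ come from a single stage, so $N$ is well-founded, and we take it to be transitive. Each $k_\beta$ fixes the ordinals below $\omega_1^{N_\beta}=\delta_\beta$. Hence $j(\omega_1^V)=\sup_\beta\delta_\beta=\kappa$.

A countable sequence of elements of $N$ has the form $\langle j(f_n)(k_\beta(a_n)):n<\omega\rangle$, with $f_n\in V$ and $a_n\in N_\beta$ for a single $\beta$. By the $\kappa$-chain condition there are a function $F\in V$ on an ordinal $\mu<\kappa$, and ordinals $\alpha_n<\mu$, with $f_n=F(\alpha_n)$. Let
\[
y=\{(n,j_\beta(\alpha_n),a_n):n<\omega\}.
\]
For some $\gamma>\beta$, $k_{\beta\gamma}[y]$ is a countable set of $N_\gamma$. Its image under $k_\gamma$ is therefore
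\[
\{(n,j(\alpha_n),k_\beta(a_n)):n<\omega\}.
\]
From this set and $j(F)$, $N$ computes the given sequence.\qed

\medskip

Supercompactness was used only in Lemma \ref{tower}. We do not know how far the hypothesis can be lowered.

\begin{question}
Does $\Coll(\omega_1,{<}\kappa)$ add an $\omega_1$-dense ideal on $\omega_1$ when $\kappa$ is the least supercompact cardinal, or a measurable Woodin cardinal?
\end{question}

\end{document}
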